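\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\uJ}{{\underline{J}}}
\newcommand{\sT}{\mathsf{T}}
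\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\tr}{tr}

\title[Kazhdan--Laumon forms and the Tate conjecture]{Kazhdan--Laumon forms of the unipotent discrete series and the Tate conjecture for Deligne--Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kazhdan and Laumon proposed in 1988 to obtain the discrete series of a finite reductive group as twisted forms of the principal series, by dividing a space spanned by twisted Weil sheaves by the kernel of an Ext pairing. Braverman and Polishchuk carried this out for nonsingular characters of tori, and Morton-Ferguson defined the pairing for all characters. These results do not produce the cuspidal unipotent representations. We give a construction of the same kind on a partial flag variety, with Lusztig's finite group in place of the Weyl group, and show that it produces every cuspidal unipotent representation of every simple group not of type $E_7$ or ${}^2A_n$. The geometry behind the construction also supplies algebraic cycles. We use them to prove the Tate conjecture, in every codimension, for all the compactified Deligne--Lusztig varieties $\overline{X}(s_1,\dots,s_r)$ of every simple group over every finite field.
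\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a simple group over $\Fq$ with Frobenius map $F$. The principal series of $G^F$ is a space of functions on a homogeneous variety. It can be recovered from the Weil sheaves on that variety by dividing their Grothendieck group by the kernel of the pairing given by traces of Frobenius on Ext groups. The idea of Kazhdan and Laumon \cite{KL} was that the discrete series should come from the same sheaves with a different Frobenius. They glued copies of the category of perverse sheaves on the basic affine space into a category on which the Weyl group acts, and they used this action to twist $F$.

Their pairing rested on a finiteness conjecture, which Bezrukavnikov and Polishchuk disproved \cite{P}. Braverman and Polishchuk \cite{BP} avoided the conjecture for nonsingular characters of tori, and they recovered the corresponding Deligne--Lusztig representations. Morton-Ferguson \cite{MF} proved a substitute conjectured by Polishchuk and defined the pairing for an arbitrary character. Eteve \cite{E} identified the cohomology of the gluing kernels along the graph of Frobenius with Deligne--Lusztig cohomology. None of these works realizes a cuspidal unipotent representation by twisted Weil sheaves. These representations lie at the opposite end of the discrete series from the nonsingular ones.

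Our first theorem shows that they too are forms of a principal series, once the principal series is allowed to be degenerate. Recall that the cuspidal unipotent representations of $G^F$, when there are any, lie in a single family $\cF$, to which Lusztig attaches a finite group $\Gamma$. In Section~\ref{sec:KL} we define, for a suitable parabolic subgroup $P$, a category $\mathcal{A}_P$ of complexes on $G/P$ with an action of a convolution monad. It carries commuting actions of $G$ and $\Gamma$. For $a\in\Gamma$, let $V_a$ be the span of its $a$-twisted Weil objects modulo the kernel of the Ext pairing.

\begin{theorem}\label{thm:KL}
Let $G$ be an adjoint simple group over $\Fq$ such that $G^F$ has a cuspidal unipotent representation, and suppose that $G$ is not of type $E_7$ or ${}^2A_n$. Then for every $a\in\Gamma$ there is an isomorphism of $G^F\times Z_\Gamma(a)$-modules
\[
V_a\cong\bigoplus_{\sigma\in\Irr Z_\Gamma(a)}\rho_{a,\sigma}\otimes\sigma^*.
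\]
Each $\rho_{a,\sigma}$ is irreducible, and $(a,\sigma)\mapsto\rho_{a,\sigma}$ is a bijection from the set of conjugacy classes of pairs $(a,\sigma)$ onto $\cF$. In particular, every cuspidal unipotent representation arises in this way.
\end{theorem}

In type $E_8$, for example, $\Gamma=S_5$. The seven forms of $\mathcal{A}_P$ give $39$ irreducible representations, among them all $13$ cuspidal unipotent ones.

Twisted forms become isomorphic over $\overline{\mathbb{F}}_q$. This suggests that cuspidal classes in Deligne--Lusztig cohomology should be algebraic for the same reason as principal series classes. For a sequence of simple reflections $s_1,\dots,s_r$, not necessarily reduced, let $\overline{X}(s_1,\dots,s_r)$ be the smooth projective variety of \cite[\S9]{DL}. The Frobenius eigenvalues on its cohomology $H^{2i}(i)$ are roots of unity, so the Tate conjecture predicts that all of its even cohomology is algebraic. Our second theorem confirms this.

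\begin{theorem}\label{thm:tate}
Let $G$ be any simple group over any finite field, and let $X=\overline{X}(s_1,\dots,s_r)$, regarded as a variety over $\overline{\mathbb{F}}_q$. For every $i$ and every prime $\ell\nmid q$, the cycle map
\[
\CH^i(X)\otimes\mathbb{Q}_\ell\longrightarrow H^{2i}(X,\mathbb{Q}_\ell(i))
\]
is an isomorphism.
\end{theorem}

Galois descent and Poincar\'e duality give the following consequence.

\begin{corollary}
The Tate conjecture holds for $X$ over each of its finite fields of definition. Rational and numerical equivalence agree for cycles on $X$ with rational coefficients.
\end{corollary}

Theorem~\ref{thm:tate} was known for $GL_n$, where there are no cuspidal unipotent representations, by work of Orlik \cite{Or}. Ohmori \cite{Oh} proved the Tate conjecture for Coxeter elements over the minimal field of definition. Other known cases include the Hermitian hypersurfaces \cite{T}, certain surfaces \cite{R}, and the orthogonal varieties of \cite[\S6.3]{LZ}. Digne, Michel and Rouquier \cite[\S3.4]{DMR}, building on Lusztig's work, showed that the $G^F$-invariant classes on a product of two such varieties are algebraic; see \cite{Ba} for a recent application to Picard groups. Their result reduces the problem to finding one nonzero cycle for each cuspidal unipotent representation. These cycles are what we construct.

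Both theorems rest on a Whittaker functor $\mu_\chi$ on the Hecke category of $G/P$. Its definition does not involve Frobenius, but for each rational form of $\chi$ it computes a space of Whittaker vectors in Deligne--Lusztig cohomology. It is monoidal, and it identifies a quotient of the Hecke category with $\mathrm{Rep}(\Gamma)$. All the cycles are then obtained by convolution from a few elementary configurations. In type $E_8$ the configuration is the set of five points in which a general $\mathbb{P}^3$ meets $\mathrm{Gr}(2,5)$.

Several ingredients have close precedents. The abstract structure of the cell categories is known from \cite{BFO}, and $\mu_\chi$ is an $\ell$-adic counterpart of the functor to $W$-algebra bimodules used in \cite{LO}. The intermediate Theorem~\ref{thm:forms} is a case of a conjecture of Kawanaka \cite{K}, studied for good $p$ in \cite{BDT}. We need it for all $p$ and $q$, and we prove it using the partial Frobenius maps which underlie \cite{L15}. The varieties $Y_\chi(J,D)$ below are of the kind introduced in \cite{DLP}. The realization of the cuspidal unipotent representation of $Sp_4$ inside the Weil representation is a prototype of Theorem~\ref{thm:KL}.

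We do not treat the Suzuki and Ree groups. Nor does Theorem~\ref{thm:KL} treat non-unipotent representations, and the category $\mathcal{A}_P$ is an analogue of the one in \cite{KL} rather than that category itself.

\subsection{Layout of the paper}
Section~\ref{sec:prelim} collects what we use from Lusztig's classification. Section~\ref{sec:inv} treats invariant cycles on products. In Section~\ref{sec:adm} we choose the parabolic subgroups, and in Section~\ref{sec:whit} we study the Whittaker functor and its forms. We prove Theorem~\ref{thm:tate} in Section~\ref{sec:tate}. In Section~\ref{sec:KL} we construct $\mathcal{A}_P$ and prove Theorem~\ref{thm:KL}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Background and notation}

\subsubsection{General setup}
Varieties are over $k=\overline{\mathbb{F}}_q$, of characteristic $p$. Sheaves, representations and Chow groups have coefficients in $\Lambda=\overline{\mathbb{Q}}_\ell$, and we omit Tate twists. We denote pullbacks of complexes by substituting variables, and we write $\int$ for direct image with compact supports.

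The group $G$ is absolutely simple, and we may take it to be adjoint. Fix an $F$-stable Borel pair $T\subset B$, with Weyl group $(W,S)$. For $J\subset S$, let $P_J$ be the standard parabolic subgroup and $w_J$ the longest element of $W_J$. When $p=2$, the exceptional isogeny identifies the finite groups of types $B_n$ and $C_n$, and it induces universal homeomorphisms between their flag varieties. These affect neither \'etale sheaves nor rational Chow groups, so in type $B$ we assume that $p\ne2$.

\subsubsection{Deligne--Lusztig varieties}
For a sequence $\uJ=(J_1,\dots,J_r)$ of subsets of $S$, set
\begin{align*}
Z_\uJ&=\{(B_0,\dots,B_r)\in(G/B)^{r+1} : B_{t-1}\text{ and }B_t\text{ have the same image in }G/P_{J_t}\},\\
X_\uJ&=\{(B_0,\dots,B_r)\in Z_\uJ : B_r=F(B_0)\}.
\end{align*}
Both varieties are smooth and projective. When $J_t=\{s_t\}$ for all $t$, the second is $\overline{X}(s_1,\dots,s_r)$. The unipotent representations are the irreducible constituents of the $G^F$-modules $H^*(X_\uJ)$. We write $\overline{X}_w\subset G/B$ for the closure of the Deligne--Lusztig variety of $w\in W$.

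\subsubsection{Whittaker vectors}
Fix a nontrivial character $\psi$ of $\Fq$, with Artin--Schreier sheaf $\cL_\psi$. For a homomorphism $\chi:N\to\mathbb{G}_a$ on a connected unipotent subgroup of $G$, put $\cL_\chi=\chi^*\cL_\psi$. Let $\lambda(g)=g^{-1}F(g)$ be the Lang map. If $N$ and $\chi$ are defined over $\Fq$, then $\cL_\chi$ is the summand of $(\lambda|_N)_*\Lambda$ on which $N^F$ acts by a certain character. For a $G^F$-module $M$, let $M^\chi$ be the eigenspace of this character. The next lemma compares averaging over $N^F$ with averaging over $N$; compare \cite{E}.

\begin{lemma}\label{lem:van}
Let $\varphi:Y\to Y'$ be a morphism of $G$-varieties with $\varphi(gy)=F(g)\varphi(y)$, and let $K$ be a $G$-equivariant complex on $Y\times Y'$. Let $C\subset Y$ be an $N$-stable subvariety such that $R\Gamma_c(N_{\varphi(y)},\cL_\chi)=0$ for all $y\in C$. Then $\big(\int_{y\in C}K(y,\varphi y)\big)^\chi=0$.
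\end{lemma}

\begin{proof}
Pulling back along the action map $N\times C\to C$ changes the integral only by a shift, and the integrand becomes $K(y,\lambda(n)\varphi y)$. The $\chi$-part is therefore a shift of $\int_{y\in C}\int_{u\in N}K(y,u\varphi y)\otimes\cL_\chi(u)$. The inner integral vanishes on each coset $uN_{\varphi(y)}$.
\end{proof}

\subsection{Cells and families}
Let $\bH$ be the Hecke algebra of $W$ over $\mathbb{Q}(v)$, with Kazhdan--Lusztig basis $C'_w$. We order the two-sided cells so that the cell of the identity is maximal. The $C'_w$ with $w\le\bc$ span an ideal $\bH_{\le\bc}$, which maps onto the product of the algebras $\mathrm{End}(E)$ for the simple modules $E$ belonging to $\bc$. The element $C'_w$ kills these modules unless $\bc\le w$. For a finite group $\Gamma$, let $\mathcal{M}(\Gamma)$ be the set of conjugacy classes of pairs $(a,\sigma)$ with $a\in\Gamma$ and $\sigma\in\Irr Z_\Gamma(a)$.

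We use the following results of Lusztig, which hold for all $q$.

\begin{enumerate}[(L1)]
\item \cite[3.8, 4.23]{L84}. Let $R_{\tilde E}$ be the almost character attached to an extension $\tilde E$ of an $F$-stable simple module $E$. For a unipotent representation $\rho$, the modules $E$ with $\langle\rho,R_{\tilde E}\rangle\ne0$ form a nonempty set, and they all belong to one cell $\bc(\rho)$. Set
\[
\tau_\rho(h)=\sum_E\langle\rho,R_{\tilde E}\rangle\tr(hF,\tilde E),\qquad h\in\bH.
\]
Then $\rho$ occurs in $IH^*(\overline{X}_w)$ if and only if $\tau_\rho(C'_w)\neq0$.

\item \cite[Ch.~4]{L84}. Each $F$-stable cell $\bc$ has a finite group $\Gamma_\bc$ attached to it. The family $\{\rho:\bc(\rho)=\bc\}$ has $|\mathcal{M}(\Gamma_\bc)|$ elements. For $E$ belonging to $\bc$, the leading coefficient $f_E$ of the Schur element of $E$ is at most $|\Gamma_\bc|$.

\item \cite[Ch.~14, 15, 18--20]{L03}. Let $\bc$ be the cell of $w_I$, so that the $a$-function equals $\ell(w_I)$ on $\bc$ and is larger on lower cells. Let $\bh$ be the set of $w\in\bc$ which are longest in $W_IwW_I$; this is the intersection of the left and right cells of $w_I$. The elements $t_w$, $w\in\bh$, of the asymptotic Hecke algebra span a ring with unit $t_{w_I}$, and $t_{w_I}$ occurs in $t_wt_{w^{-1}}$. Any homomorphism $d$ from this ring to $\mathbb{Q}$ satisfies $\sum_{w\in\bh}d(t_w)^2=f_E$ for some $E$ belonging to $\bc$.

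\item \cite[Ch.~13]{C}. Cuspidal unipotent representations exist only in type $E_7$, in type ${}^2A_{n-1}$ with $n=m(m+1)/2$, and in the split and twisted forms of the types in Table~\ref{tab}. In the unitary case there is one, labelled by the partition $(m,\dots,2,1)$. In the cases of the table they all lie in the family of the special nilpotent orbit shown there.
\end{enumerate}

The orbits in the table are even. The set $I$ consists of the nodes with label $0$ in the weighted Dynkin diagram, and $L$ is the Levi subgroup of $P_I$, written up to isogeny. Each orbit is the Richardson orbit of $P_I$, so its cell is the cell of $w_I$. These families are stable under tensoring with the sign character, so the two usual conventions for matching families with cells agree on them.

\begin{table}[ht]
\[
\begin{array}{c|c|c|c}
G&\text{orbit}&L,\text{ or }S\smallsetminus I&\Gamma_\bc\\ \hline
B_{m(m+1)}&(2m+1,(2m-1)^2,\dots,1^2)&GL_1\times GL_3\times\dots\times GL_{2m-1}\times SO_{2m+1}&(\mathbb{Z}/2)^m\\
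C_{m(m+1)}&((2m)^2,\dots,4^2,2^2)&GL_2\times GL_4\times\dots\times GL_{2m}&(\mathbb{Z}/2)^m\\
D_{m^2}&((2m-1)^2,\dots,3^2,1^2)&GL_2\times\dots\times GL_{2m-2}\times SO_{2m}&(\mathbb{Z}/2)^{m-1}\\
G_2&G_2(a_1)&\{\alpha_2\}&S_3\\
F_4&F_4(a_3)&\{\alpha_2\}&S_4\\
E_6&D_4(a_1)&\{\alpha_4\}&S_3\\
E_8&E_8(a_7)&\{\alpha_5\}&S_5
\end{array}
\]
\caption{Simple roots are numbered as in Bourbaki. In the partitions, exponents denote multiplicities.}\label{tab}
\end{table}

\section{Invariant cycles on products}\label{sec:inv}

\subsection{A stratification of the product}
For sequences of simple reflections, the following result is contained in \cite[\S3.4]{DMR}. We include a proof in the form we need. The stratification is that of \cite[Ch.~2--3]{L84}.

\begin{proposition}\label{prop:inv}
The cycle map $\CH^*(X_\uJ\times X_{\uJ'})^{G^F}\to H^*(X_\uJ\times X_{\uJ'})^{G^F}$ is bijective.
\end{proposition}

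\begin{proof}
Record a point of the product as the sequence of pairs
\[
(z_0,\dots,z_m)=\big((B_0,B_0'),(B_1,B_0'),\dots,(B_r,B_0'),(B_r,B_1'),\dots,(B_r,B'_{r'})\big),
\]
so that $z_m=F(z_0)$. Stratify the product by prescribing the $G$-orbit of each $z_t$, and let $\Sigma$ be a nonempty stratum.

Choose a $T$-fixed point $b$ in the orbit of $z_0$. Its stabilizer $H$ is connected and solvable, with maximal torus $T$. Let $Z$ be the variety of sequences in the prescribed orbits which satisfy the incidence conditions and have $z_0=b$, with no condition involving $F$. Given $z_{t-1}$, the choices for $z_t$ form a Schubert cell in some $P_J/B$. Hence $Z$ is a tower of affine space bundles, and it has a $T$-fixed point $z^*$.

The variety $\{(g,z)\in G\times Z:z_m=\lambda(g)F(b)\}$ is an $H$-torsor over $\Sigma$, through $(g,z)\mapsto gz$. It is also a $G^F$-torsor over
\[
M=\{(x,z)\in G\times Z:z_m=xF(b)\},\qquad h\cdot(x,z)=(hxF(h)^{-1},hz).
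\]
So $\Sigma$ is smooth and equidimensional. If $\mathsf{A}^*$ denotes either Chow groups or cohomology, then
\[
\mathsf{A}^*(\Sigma)^{G^F}=\mathsf{A}^*_H(M)=\mathsf{A}^*_T(M).
\]

Now $M\to Z$ is an $F(H)$-torsor. Dividing by the unipotent radical of $F(H)$ gives a $T$-equivariant $T$-torsor over $Z$. Its fibre over $z^*$ is $nT$ for some $n\in N_G(T)$, and $t\in T$ acts on this fibre by multiplication by $n^{-1}tn\,F(t)^{-1}$. This map is an isogeny of $T$. The equivariant Chern classes of the torsor are therefore free generators of the polynomial ring $\mathsf{A}^*_T(Z)=\mathsf{A}^*_T(\mathrm{pt})$, and the Gysin sequences give $\mathsf{A}^*_T(M)=\Lambda$.

Thus the invariant Chow groups and the invariant Borel--Moore homology of $\Sigma$ both have basis $[\Sigma]$. By the localization sequences, the closures of the strata span the source of the cycle map. They form a basis of its target, since the connecting maps vanish for reasons of parity.
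\end{proof}

\subsection{Elementary classes}

\begin{defn}
Let $X$ be smooth and projective. A class in $H^*(X)$ is \emph{elementary} if it is a linear combination of images, under algebraic correspondences, of classes on supersingular abelian varieties. A unipotent representation is \emph{elementary} if it occurs in the space of elementary classes of some $X_\uJ$.
\end{defn}

We allow abelian varieties of dimension zero, so algebraic classes are elementary. The even cohomology of a supersingular abelian variety is generated by divisors \cite{T}, so elementary classes of even degree are algebraic.

\begin{corollary}\label{cor:one}
A unipotent representation $\rho$ occurs in the groups $H^i(X_\uJ)$ for only one parity of $i$. If $\rho$ is elementary, then the $\rho$-isotypic component of every $H^*(X_\uJ)$ consists of elementary classes.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:inv} and Poincar\'e duality, every $G^F$-linear map $H^*(X_\uJ)\to H^*(X_{\uJ'})$ is induced by an algebraic correspondence.
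\end{proof}

\section{Admissible parabolic subgroups}\label{sec:adm}

\subsection{Generic characters}
Fix an $F$-stable subset $I\subset S$. Let $P=P_I$, let $L\supset T$ be its Levi subgroup, and let $N$ be the unipotent radical of the opposite parabolic. Write $\cP=G/P$, with base point $o$ and open cell $No$. Let $\bc$ be the cell of $w_I$ and $\cF$ its family.

The \emph{degree} of a root is the sum of its coefficients on the simple roots outside $I$. Let $\fv$ be the quotient of $N$ by the subgroup generated by the root subgroups of degree at most $-2$. It is a representation of $L$, isomorphic to the sum of the root spaces of degree $-1$. We regard $\chi\in\fv^*$ as a homomorphism $N\to\mathbb{G}_a$, and we put $\Gamma_\chi=\pi_0(L_\chi)$.

Given $J\subset I$ and $D\subset S\smallsetminus I$, let $\fv_{J,D}\subset\fv$ be the sum of the images of the groups $N\cap P_{J\cup\{s\}}$ for $s\in D$. It is stable under $Q_J=L\cap P_J$. Define
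\[
Y_\chi(J,D)=\{lQ_J\in L/Q_J:\chi(l\,\fv_{J,D})=0\}.
\]

\begin{defn}\label{def:adm}
The parabolic $P$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}[(a)]
\item In the complex Lie algebra of the same type, $I$ is the set of nodes with label $0$ for an even nilpotent orbit.
\item The group $L$ has an open orbit $\Omega\subset\fv^*$. For $\chi\in\Omega^F$, we have $\Gamma_\chi\cong\Gamma_\bc$, and $F$ acts on $\Gamma_\chi$ by an inner automorphism.
\item For $\chi\in\Omega$, the group $\Gamma_\chi$ acts faithfully on the set of irreducible components of $\coprod_{J,D}Y_\chi(J,D)$.
\end{enumerate}
\end{defn}

The centre of $L$ contains a split one-dimensional torus which acts on $\fv$ by all nonzero scalars. Thus replacing $\chi$ by $-\chi$ changes nothing in what follows.

\begin{lemma}\label{lem:rel}
Let $P$ be admissible, $\chi\in\Omega$, and $x\in\cP\smallsetminus No$. Then the stabilizer $N_x$ has a subgroup which $\chi$ maps isomorphically onto $\mathbb{G}_a$.
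\end{lemma}

\begin{proof}
Write $x=nlwo$ with $n\in N$, $l\in L$ and $w\notin W_I$. Let $\fv_w\subset\fv$ be spanned by the root spaces of degree $-1$ which belong to $wPw^{-1}$. It suffices to show that $L\fv_w^\perp$ is not dense in $\fv^*$. Indeed, it then misses $\Omega$, and we can take the conjugate by $nl$ of a suitable root subgroup.

Over $\mathbb{C}$, identify $\fv^*$ with the sum of the root spaces of degree $1$. A general element $e$ of this space belongs to the even orbit in (a). Its $P$-orbit is dense in the nilradical of $P$, and its centralizer is contained in $P$. Hence $P$ is the only one of its conjugates whose nilradical contains $e$. Since $\fv_w^\perp$ lies in the nilradical of $wPw^{-1}$, the set $L\fv_w^\perp$ is not dense.

All these objects are defined over $\mathbb{Z}$. There is therefore a polynomial $f$ with coprime integer coefficients such that $f(l\xi)=0$ identically on $L\times\fv_w^\perp$. Its reduction modulo $p$ is nonzero and satisfies the same identity.
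\end{proof}

\subsection{The cuspidal families}

\begin{proposition}\label{prop:adm}
The parabolic subgroups in Table~\ref{tab} are admissible, for every $\Fq$-form of $G$.
\end{proposition}

\begin{proof}
Condition (a) holds by the choice of $I$, and $I$ is stable under diagram automorphisms. Wherever a symmetric power appears below, the corresponding simple root is long. That summand of $\fv$ is then a Weyl module, so its dual is a space of polynomial forms even when $p=2$ or $3$.

\emph{Exceptional types.} Here $L_\chi$ maps bijectively onto the stabilizer of the line $k\chi$ in the adjoint group of $L$. We take $D=S\smallsetminus I$. The spaces $\fv^*$ are the familiar prehomogeneous spaces of \cite{WY} and \cite[\S3]{BSW}.
\begin{itemize}
\item In type $G_2$, $\chi$ is a binary cubic form. The group $PGL_2$ is simply transitive on ordered triples of distinct points, so $\Gamma_\chi=S_3$. The variety $Y_\chi(\varnothing,D)$ consists of the three roots of $\chi$.
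\item In type $F_4$, $\chi$ is a pair of ternary quadratic forms. A general pencil of conics is determined by its four base points, and $PGL_3$ is simply transitive on general ordered quadruples. So $\Gamma_\chi=S_4$. The variety $Y_\chi(\{\alpha_1,\alpha_4\},D)$ is the base locus.
\item In type $E_6$, $\chi$ is a pair of $3\times3$ matrices. A general pair is equivalent to a diagonal one, and the stabilizer is an extension of $S_3$ by a torus. The variety $Y_\chi(\{\alpha_1,\alpha_5,\alpha_6\},D)$ consists of the three singular members of the pencil, each with its kernel.
\item In type $E_8$, $\chi$ is a quadruple of alternating forms on $k^5$. The $\mathbb{P}^3$ which they span meets $\mathrm{Gr}(2,5)$ in five points. These form a hyperplane section of an elliptic normal quintic, so any four of them span the $\mathbb{P}^3$. A general ordered quadruple of planes in $k^5$ has the normal form
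\[
\langle a_1,a_2\rangle,\quad\langle b_1,b_2\rangle,\quad\langle a_1+b_1,c\rangle,\quad\langle a_2+b_2,c+a_1+a_2\rangle,
\]
whose stabilizer in $PGL_5$ is trivial. So there is an open orbit and $\Gamma_\chi=S_5$. For $J=I\smallsetminus\{\alpha_1,\alpha_6\}$, the variety $Y_\chi(J,D)$ parametrizes a form in the $\mathbb{P}^3$ together with an isotropic hyperplane. It consists of one projective line over each of the five points.
\end{itemize}
This proves (b) and (c), because every automorphism of $S_3$, $S_4$ and $S_5$ is inner.

\emph{Classical types.} Let $U_j$ be the standard representations of the factors of $L$. In types $C$ and $D$ we have $\dim U_j=2j$ for $1\le j\le m$. In type $B$ we have $\dim U_j=2j+1$ for $0\le j\le m$. An element $\chi$ consists of linear maps $U_j\to U_{j+1}$ and, in type $C$, a quadratic form on $U_m$. In types $B$ and $D$ the space $U_m$ already carries a quadratic form.

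Let $\Omega$ be the locus where the maps are injective and the form is nondegenerate on every $U_j\subset U_m$. This is one orbit, by Witt's theorem. The stabilizers in types $C$, $D$ and $B$ are $O_2^m$, $S(O_2^m)$ and $S(O_1\times O_2^m)$, where $S$ refers to the Dickson invariant if $p=2$. Their component groups are those in the table, also after passing to the adjoint group. For $m\ge3$, and in types $B$ and $C$, the map $F$ fixes the sign character of each factor $O_2$. In type $D_4$ the component group has order two. This proves (b).

For (c), fix $i$. Choose $Q_J$ so that $L/Q_J$ parametrizes one subspace $A_j\subset U_j$ for each $j\ge i$, as specified below. Let $D$ consist of the nodes of the maps $U_j\to U_{j+1}$ with $j\ge i$, together with the long node in type $C$.
\begin{itemize}
\item In type $C$, let $1\le i\le m$ and $\dim A_j=i$. The equations of $Y_\chi(J,D)$ say that $A_i=\dots=A_m$ and that this subspace is totally singular. So $Y_\chi(J,D)$ is the variety of maximal totally singular subspaces of $U_i$.
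\item In type $D$, let $1\le i<m$ and $\dim A_j=i$ for $j<m$, and let $A_m$ be maximal totally singular in a fixed family. The equations are $A_i=\dots=A_{m-1}\subset A_m$. So $Y_\chi(J,D)$ is a bundle with irreducible fibres over the variety of maximal totally singular subspaces of $U_i$.
\item In type $B$, let $0\le i<m$ and $\dim A_j=i+1$ for $j<m$, and let $A_m$ be maximal isotropic. The equations are $A_i=\dots=A_{m-1}\subset A_m^\perp$. Then $C=A_i\cap A_m$ is maximal isotropic in $U_i$, $A_i=C^\perp\cap U_i$, and $A_m=C\oplus C'$ with $C'$ maximal isotropic in $U_i^\perp$. So $Y_\chi(J,D)$ is the variety of pairs $(C,C')$.
\end{itemize}
In each case there are two components. They are permuted through the sign character of $O(U_i)$ in types $C$ and $D$, and of $O(U_i^\perp)$ in type $B$. As $i$ varies, these characters separate the elements of $\Gamma_\chi$.
\end{proof}

\section{The Whittaker functor and its forms}\label{sec:whit}

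Throughout this section $P$ is admissible and $\chi,\chi'\in\Omega$.

\subsection{A monoidal functor}

\subsubsection{The Hecke category}
Let $\cH=D^b_G(\cP\times\cP)$, with convolution $(K*K')(x,z)=\int_yK(x,y)\otimes K'(y,z)$. It acts on $D^b_c(\cP)$ by $(K*A)(x)=\int_yK(x,y)\otimes A(y)$. We call $K$ perverse if $K(o,-)$ is perverse. The simple perverse objects are the intersection complexes $K_w$ of the orbits, indexed by the longest elements $w$ of the double cosets of $W_I$. The unit is $K_{w_I}$. Since $\cP$ is smooth and projective, $K_w$ has a dual, which is a shift of $K_{w^{-1}}$.

By the decomposition theorem, semisimple complexes are closed under convolution. Their split Grothendieck ring, tensored with $\mathbb{Q}(v)$, is $e\bH e$. Here $e=C'_{w_I}/\pi$ is the idempotent multiple of $C'_{w_I}$, and $[K_w]=C'_w/\pi$.

\subsubsection{Definition of the functor}
Let $j:N\cong No\to\cP$ be the inclusion. Set $\cW_\chi=j_!\cL_\chi$ and
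\[
\mu_\chi(K)=(K*\cW_\chi)_o=\int_{u\in N}K(o,uo)\otimes\cL_\chi(u).
\]

\begin{proposition}\label{prop:mu}
We have $K*\cW_\chi\cong\mu_\chi(K)\otimes\cW_\chi$. The functor $\mu_\chi$ is monoidal and $t$-exact, and $\mu_\chi(K_w)\ne0$ if and only if $w\in\bh$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rel}, every $(N,\cL_\chi)$-equivariant complex on $\cP$ vanishes off $No$. It is therefore the tensor product of $\cW_\chi$ with its stalk at $o$. This proves the first assertion and shows that $j_!\cL_\chi=j_*\cL_\chi$. It also gives an isomorphism
\begin{equation}\label{eq:mon}
\mu_\chi(K)\otimes\mu_\chi(K')\xrightarrow{\ \sim\ }\mu_\chi(K*K'),
\end{equation}
which is extension by zero along the open embedding $N\times N\to\cP\times No$, $(u,u')\mapsto(uo,uu'o)$.

Locally in $y$, the complex $K(x,y)\otimes\cW_\chi(y)$ is an external product. Hence it is both the $!$-extension and the $*$-extension of its restriction to $\cP\times No$. By $N$-equivariance this remains true on the slice $x=o$. So
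\[
\mu_\chi(K)=R\Gamma_c(N,K(o,-)\otimes\cL_\chi)=R\Gamma(N,K(o,-)\otimes\cL_\chi).
\]
Since $N$ is affine, Artin's vanishing theorem gives $t$-exactness.

If $w\in\bh$, then the unit is a summand of $K_w*K_{w^{-1}}$ by (L3), so $\mu_\chi(K_w)\ne0$. Conversely, suppose that $\mu_\chi(K_w)\ne0$. Then $\mu_\chi$ does not kill the coevaluation map from the unit to the semisimple complex $K_w*K_w^\vee$. By $t$-exactness, a map $K_{w_I}\to K_y[n]$ which is not killed has $n=0$, and so it is an isomorphism. Thus $C'_{w_I}$ occurs in $C'_wC'_{w^{-1}}$. Since also $w\le w_I$ in the two-sided order, $w\in\bc$.
\end{proof}

We call $K\in\cH$ \emph{degenerate} if $\mu_\chi(K)=0$. By the proposition, this means that no perverse constituent of $K$ is indexed by $\bh$, so the condition does not depend on $\chi$.

Let $\Gamma(\chi,\chi')$ be the set of connected components of $\{l\in L:l\chi=\chi'\}$. Conjugation by $l$ gives a monoidal isomorphism $\mu_\chi\to\mu_{\chi'}$. It depends only on the component $\gamma$ of $l$, and we denote it by $\gamma$. If $\chi$ and $\chi'$ are rational, then pullback by Frobenius gives monoidal isomorphisms $F^*:\mu_\chi(K)\to\mu_\chi(F^*K)$, and
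\begin{equation}\label{eq:semi}
\gamma\circ F^*=F^*\circ F(\gamma).
\end{equation}

\subsection{Algebraic functionals and the Tannakian group}
Let $Z=Z_\uJ$, and let $p_1,p_2:Z\to\cP$ be given by the images of $B_0$ and $B_r$. The complex $K_Z=(p_1,p_2)_!\Lambda$ is semisimple. These correspondences are closed under composition:
\[
Z_\uJ\times_\cP Z_{\uJ'}=Z_{(\uJ,I,\uJ')},\qquad K_Z*K_{Z'}=K_{Z\times_\cP Z'}.
\]
Put $Z^\circ=p_1^{-1}(o)\cap p_2^{-1}(No)$, and define $u:Z^\circ\to N$ by $p_2(z)=u(z)o$. Then $\mu_\chi(K_Z)=H^*_c(Z^\circ,u^*\cL_\chi)$.

Let $Y\subset Z^\circ$ be a closed irreducible subvariety on which $\chi\circ u=0$. The sheaf $u^*\cL_\chi$ is canonically trivial on $Y$, so the fundamental class of $Y$ is a functional on $\mu_\chi(K_Z)$. Let $\mathrm{Alg}_\chi(Z)\subset\mu_\chi(K_Z)^*$ be the span of these functionals. It is a $\Gamma_\chi$-submodule.

The map \eqref{eq:mon} is extension by zero along $Z^\circ\times Z'^\circ\to(Z\times_\cP Z')^\circ$, $(z,z')\mapsto(z,u(z)z')$. Taking closures of products of subvarieties gives
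\begin{equation}\label{eq:alg}
\mathrm{Alg}_\chi(Z)\otimes\mathrm{Alg}_\chi(Z')\subset\mathrm{Alg}_\chi(Z\times_\cP Z').
\end{equation}

\begin{lemma}\label{lem:hess}
Every irreducible representation of $\Gamma_\chi$ occurs in $\mathrm{Alg}_\chi(Z_\uJ)$ for some $\uJ$.
\end{lemma}

\begin{proof}
Every irreducible representation of a finite group occurs in a tensor power of a faithful one. By \eqref{eq:alg} and condition (c), it is therefore enough to find the permutation representation on the irreducible components of each $Y=Y_\chi(J,D)$. Write $D=\{s_1,\dots,s_r\}$, and take $Z=Z_\uJ$ with $J_t=J\cup\{s_t\}$.

A point of $G/B$ lies over $No$ exactly when, for every $s\notin I$, its image in $G/P_{S\smallsetminus\{s\}}$ lies in the open cell. Along a sequence $(B_t)\in Z^\circ$, this image changes at most once, and it lies in the open cell at both ends. Hence every $B_t$ lies over $No$. Write $B_t=n_tl_tB$, with $n_t\in N$, $l_t\in L$ and $n_0=1$.

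We have $NL\cap P_{J_t}=(N\cap P_{J_t})Q_J$. The incidence conditions therefore say that all the $l_t$ define the same coset $lQ_J$, and that
\[
u_t:=n_{t-1}^{-1}n_t\in l(N\cap P_{J_t})l^{-1}.
\]
So $g:Z^\circ\to L/Q_J$, $(B_t)\mapsto lQ_J$, is a fibre bundle with irreducible fibres, and $\chi\circ u=\sum_t\chi(u_t)$.

This function vanishes on $g^{-1}(Y)$. On any other fibre, $\chi$ is nonzero on a root subgroup of one of the groups $l(N\cap P_{J_t})l^{-1}$, so $u^*\cL_\chi$ has no compactly supported cohomology there. Thus restriction gives $\mu_\chi(K_Z)\cong H^*_c(g^{-1}(Y))$. The fundamental classes of the irreducible components of $g^{-1}(Y)$ are linearly independent, and they span the required representation.
\end{proof}

\begin{proposition}\label{prop:tannaka}
The natural map
\[
\Lambda[\Gamma(\chi,\chi')]\longrightarrow\prod_{w\in\bh}\Hom\big(\mu_\chi(K_w),\mu_{\chi'}(K_w)\big)
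\]
is bijective.
\end{proposition}

\begin{proof}
We may assume that $\chi=\chi'$. An element of the kernel kills $\mu_\chi(K)$ for every semisimple $K$, so it is zero by Lemma~\ref{lem:hess}.

For $x,y,z\in\bh$, the multiplicity of $K_z$ in $K_x*K_y$ is the coefficient of $v^{\ell(w_I)}C'_z$ in $C'_xC'_y$. By (L3) this is the coefficient of $t_z$ in $t_xt_y$. Hence $t_w\mapsto\dim\mu_\chi(K_w)$ is a ring homomorphism. By (L2) and (L3), the target has dimension $f_E\le|\Gamma_\bc|=|\Gamma_\chi|$.
\end{proof}

\subsection{Rational forms}

\subsubsection{Whittaker vectors in Deligne--Lusztig cohomology}
For $K\in\cH$, let $\sT(K)$ be the graded $G^F$-module $H^*(\cP,K(x,Fx))$. Then $\sT(K_{Z_\uJ})=H^*(X_{(\uJ,I)})$. Also $\sT(K_w)$ has the same irreducible constituents as $IH^*(\overline{X}_w)$, because $G/B\to\cP$ is a flag bundle.

\begin{lemma}\label{lem:trace}
For $\chi\in\Omega^F$, extension by zero from $No$ gives an isomorphism $\mu_\chi(K)\cong\sT(K)^\chi$. It is functorial in $K$, and an element $l\in L^F$ acts through its class in $\Gamma(\chi,l\chi)$.
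\end{lemma}

\begin{proof}
On $No$ the complex $K(x,Fx)$ is the pullback of $K(o,-)$ by the Lang map of $N$. The $\chi$-part of its compactly supported cohomology is therefore $\mu_\chi(K)$. The complement contributes nothing, by Lemmas~\ref{lem:van} and~\ref{lem:rel}.
\end{proof}

\begin{lemma}\label{lem:low}
If $\rho$ occurs in some $\sT(K)$ and $\rho\notin\cF$, then $\rho$ occurs in $\sT(K_w)$ for some degenerate $K_w$.
\end{lemma}

\begin{proof}
We may take $K$ to be simple. By (L1), $\tau_\rho$ is nonzero on $e\bH e$. Hence $\bc'=\bc(\rho)$ satisfies $\bc'\le\bc$, and so $\bc'<\bc$. The algebras $e\bH e$ and $e\bH_{\le\bc'}e$ have the same image in the product of the $\mathrm{End}(E)$ for $E$ belonging to $\bc'$. Thus $\tau_\rho$ is nonzero on $e\bH_{\le\bc'}e$, which is spanned by classes of degenerate objects $K_w$.
\end{proof}

\subsubsection{The family as a set of forms}

\begin{theorem}\label{thm:forms}
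Every $\rho\in\cF$ satisfies $\rho^\chi\ne0$ for exactly one $L^F$-orbit of characters $\chi\in\Omega^F$. For fixed $\chi$, the map $\rho\mapsto\rho^\chi$ is a bijection from $\{\rho\in\cF:\rho^\chi\ne0\}$ onto $\Irr\Gamma_\chi^F$. Any constituent of a module $\sT(K)$ which has a nonzero $\chi$-vector lies in $\cF$.
\end{theorem}

\begin{proof}
Let $\cF'$ be the set of $\rho$ which occur in some $\sT(K)$ and have $\rho^\chi\ne0$ for some $\chi\in\Omega^F$. Lemmas~\ref{lem:trace} and~\ref{lem:low} give $\cF'\subset\cF$, which is the last assertion.

Let $\chi,\chi'\in\Omega^F$. An element $\xi\in\bigoplus_{\rho\in\cF'}\Hom(\rho^\chi,\rho^{\chi'})$ is induced by an element of $\Lambda[G^F]$. It therefore defines a natural transformation $\sT(K)^\chi\to\sT(K)^{\chi'}$. Lemma~\ref{lem:trace} and Proposition~\ref{prop:tannaka} turn this into an injection
\begin{equation}\label{eq:inj}
\bigoplus_{\rho\in\cF'}\Hom(\rho^\chi,\rho^{\chi'})\longrightarrow\Lambda[\Gamma(\chi,\chi')],\qquad\xi\longmapsto\sum_\gamma c_\gamma\gamma,
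\end{equation}
such that $\xi$ acts as $\sum c_\gamma\gamma$ on $\mu_\chi(K)$ for every semisimple $K$. By Lang's theorem, every $F$-fixed $\gamma$ is represented by an element of $L^F$, so it lies in the image.

We show that, conversely, $c_\gamma=0$ unless $F(\gamma)=\gamma$. Let $K$ and $K'$ be simple, perverse and not degenerate. The partial Frobenius map $\theta(x,y)=(y,Fx)$ commutes with $G^F$. It pulls $K'(x,y)\otimes K(y,Fx)$ back to $(F^*K)(x,y)\otimes K'(y,Fx)$, so it induces a $G^F$-linear map
\[
\theta^*:\sT(K'*K)\longrightarrow\sT(F^*K*K').
\]
By Lemma~\ref{lem:trace} and \eqref{eq:mon}, the $\chi$-parts can be computed on $No\times No$. There we write $x=no$, $y=nuo$ and $Fx=nuu'o$. The pair $(u,u')$ identifies the quotient by $N^F$ with $N\times N$, and the $\chi$-part of the covering is $\cL_\chi\boxtimes\cL_\chi$. In these coordinates $\theta(u,u')=(u',Fu)$, and $\theta$ fixes the fibre over $(1,1)$ pointwise. It follows that
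\[
\theta^*(b\otimes a)=F^*a\otimes b\qquad\text{for }a\in\mu_\chi(K),\ b\in\mu_\chi(K').
\]

Now $\xi$ commutes with $\theta^*$, and each $\gamma$ is monoidal. Hence
\[
\sum_\gamma c_\gamma\,\gamma F^*a\otimes\gamma b=\sum_\gamma c_\gamma\,F^*\gamma a\otimes\gamma b
\]
for all $K$, $K'$, $a$ and $b$. By \eqref{eq:semi} and Proposition~\ref{prop:tannaka}, this says that $\sum_\gamma c_\gamma(F(\gamma)-\gamma)\otimes\gamma=0$ in $\Lambda[\Gamma(\chi,\chi')]^{\otimes2}$. The claim follows.

Thus \eqref{eq:inj} is an isomorphism onto $\Lambda[\Gamma(\chi,\chi')^F]$. This space is zero if $\chi$ and $\chi'$ lie in different $L^F$-orbits. For $\chi=\chi'$ we get an algebra isomorphism $\bigoplus_{\rho\in\cF'}\mathrm{End}(\rho^\chi)\cong\Lambda[\Gamma_\chi^F]$. This proves the theorem with $\cF'$ in place of $\cF$.

It remains to count. By condition (b) and Lang's theorem, the $L^F$-orbits in $\Omega^F$ correspond to the conjugacy classes of elements $a\in\Gamma_\bc$, with $\Gamma_\chi^F\cong Z_{\Gamma_\bc}(a)$. Hence $|\cF'|=|\mathcal{M}(\Gamma_\bc)|$, and $\cF'=\cF$ by (L2).
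\end{proof}

\section{The Tate conjecture}\label{sec:tate}

\subsection{Cycles for the admissible families}

\begin{proposition}\label{prop:cyc}
Let $P$ be admissible and $\rho\in\cF$. Then $\rho^*$ occurs in the space of algebraic classes of some $X_\uJ$.
\end{proposition}

\begin{proof}
Choose $\chi\in\Omega^F$ with $\sigma=\rho^\chi\ne0$. By Lemma~\ref{lem:hess}, there is a $Z=Z_\uJ$ such that the restriction of $\mathrm{Alg}_\chi(Z)$ to $\Gamma_\chi^F$ contains $\sigma^*$. So there is a closed irreducible $Y\subset Z^\circ$, with $\chi\circ u=0$ on $Y$, whose fundamental class is nonzero on the $\sigma$-isotypic part of $\mu_\chi(K_Z)$. Put $X=X_{(\uJ,I)}$. By Lemma~\ref{lem:trace} and Theorem~\ref{thm:forms}, this $\sigma$-isotypic part lies in the $\rho$-isotypic component of $H^*(X)$.

The open subset of $X$ where $p_1\in No$ is
\[
X^\circ=\{(n,z)\in N\times Z^\circ:\lambda(n)=u(z)\}.
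\]
Consider its closed subvariety $\tilde Y=\{(n,z)\in X^\circ:z\in Y,\ \chi(n)=0\}$. Over $Y$ the function $\chi(n)$ takes values in $\Fq$, so $\tilde Y\to Y$ is a finite \'etale covering. The local sections of $\cL_\chi\subset\lambda_*\Lambda$ are functions of $\chi(n)$, so they are constant on $\tilde Y$. Therefore the functional $[\tilde Y]$ restricts on $\mu_\chi(K_Z)\subset H^*_c(X^\circ)$ to $\deg(\tilde Y/Y)\,[Y]$.

It follows that the closure of $\tilde Y$ in $X$ pairs nontrivially with the $\rho$-isotypic component of $H^*(X)$. Its class thus has a nonzero $\rho^*$-component. This component is algebraic, being a linear combination of $G^F$-translates of the cycle.
\end{proof}

\subsection{Unitary groups}
The orbit attached to a cuspidal unipotent representation of a unitary group is not even. In this case a Heisenberg group appears, and it brings in a supersingular curve.

\begin{proposition}\label{prop:unitary}
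For $n=m(m+1)/2$ with $m\ge2$, the cuspidal unipotent representation of $U_n(q)$ is elementary.
\end{proposition}

\begin{proof}
\emph{Step 1: a grading.} We work with $GL_n$. Take a basis $v_{a,j}$ of $k^n$, where $1\le a\le m$ and $j\in\{1-a,3-a,\dots,a-1\}$. Let $U_j$ be the span of the vectors with second index $j$. This grades $\fg=\mathfrak{gl}_n$.

Let $\dagger$ be the adjoint for the symmetric form which pairs $v_{a,j}$ with $v_{a,-j}$, and let a bar raise matrix entries to the power $q$. We take $F(g)=(\bar g^\dagger)^{-1}$, and we write $Fx=-\bar x^\dagger$ for $x\in\fg$. The groups $N_i=1+\fg_{\ge i}$ for $i\ge1$ are $F$-stable, and so is the parabolic $Q$ with Lie algebra $\fg_{\le0}$.

Write $\fg_1=\fl\oplus\fl'$, where $\fl$ and $\fl'$ are the sums of the spaces $\Hom(U_j,U_{j+1})$ over even and odd $j$ respectively. Both have square zero, and $F$ interchanges them. Let $P_J\supset Q$ be the parabolic with Lie algebra $\fg_{\le0}\oplus\fl$. Since $\dim U_j=\lceil(m-|j|)/2\rceil$, the blocks of $P_J$ have sizes $1,2,\dots,m$ in some order.

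Let $\nu\in\fg_{-2}$ send $v_{a,j}$ to $v_{a,j-2}$, or to $0$ if $j=1-a$. Then $\nu^\dagger=\nu$, and the orbit of $\nu$ has dimension $n^2-\sum a^2=2\dim G/P_J$. Choose $\epsilon\ne0$ with $\epsilon^q=-\epsilon$. Then
\[
\chi:N_2\to\mathbb{G}_a,\qquad\chi(1+y)=\epsilon\tr(\nu y),
\]
is a homomorphism defined over $\Fq$. The centralizer of $\nu$ lies in $\fg_{\le0}$, so the form $\beta(x,x')=\epsilon\tr(\nu[x,x'])$ is nondegenerate on $\fg_1$. It therefore pairs $\fl$ and $\fl'$ perfectly.

\emph{Step 2: an elementary class.} Let $X=\{gQ:\lambda(g)\in P_J\}$. This variety is smooth and projective, and $X_{(J)}=\overline{X}_{w_J}$ is a flag bundle over it. It contains the open subset
\[
X^\circ=\{u\in N_1:\lambda(u)\in1+\fl\}.
\]
Work in the Heisenberg group $N_1/\ker\chi$. Write $u=(1+x)(1+x')z$, with $x\in\fl$, $x'\in\fl'$ and $z\in N_2$, and put $t=\chi(z)$. Then
\[
\lambda(u)=(1-x')(1-x)(1+Fx)(1+Fx')\,z^{-1}F(z).
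\]
This lies in $1+\fl$ if and only if $x'=Fx$ and $t^q-t=\beta(x,Fx)$. By Lang's theorem for $GL(\fl)$, the nondegenerate form $\beta(x,Fx)$ becomes $\sum x_i^{q+1}$ in suitable coordinates. With $d=\dim\fl$, we obtain
\[
Y:=X^\circ/(\ker\chi)^F\cong\{t^q-t=x_1^{q+1}+\dots+x_d^{q+1}\}.
\]
The $\chi$-part of $H^*_c(Y)$ is $H^1_c(\mathbb{A}^1,\cL_\psi(x^{q+1}))^{\otimes d}$. It is nonzero. It maps isomorphically onto the $\chi$-part of $H^*(Y)$, since the sheaf $\cL_\psi(x^{q+1})$ is totally wild at infinity.

Let $C^\circ$ be the curve $t^q-t=x^{q+1}$. Its completion $C$ is the Hermitian curve, which is supersingular, so all classes on $C^d$ are elementary. Adding the $t$-coordinates gives a finite \'etale covering $(C^\circ)^d\to Y$. The closure of $(C^\circ)^d\times_YX^\circ$ in $C^d\times X$ induces a map $H^*(C^d)\to H^*(X)$. The composite
\[
H^*_c((C^\circ)^d)\to H^*(C^d)\to H^*(X)\to H^*(X^\circ)
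\]
equals
\[
H^*_c((C^\circ)^d)\twoheadrightarrow H^*_c(Y)\to H^*(Y)\hookrightarrow H^*(X^\circ),
\]
whose image has nonzero $\chi$-part. Hence some elementary $\rho$ occurs in $H^*(X_{(J)})$ and satisfies $\rho^\chi\ne0$.

\emph{Step 3: identification of $\rho$.} By (L1), $\bc(\rho)$ is at most the cell of $w_J$. Suppose it is strictly smaller. In type $A$ every cell contains some $w_{J'}$. Choose such an element in $\bc(\rho)$, so that $\ell(w_{J'})>\ell(w_J)$.

The twisted trace $\tau_\rho$ is nonzero on $\bH C'_{w_{J'}}\bH$, and hence on $\bH C'_{w_{J'}}$. So $\rho$ occurs in $IH^*(\overline{X}_w)$ for some $w$ which is longest in $wW_{J'}$. The intersection complex of the orbit of $w$ is pulled back from $G/B\times G/P_{J'}$. Lemma~\ref{lem:van}, applied to $N_2$, now gives a parabolic subalgebra $\mathfrak{p}'$ of type $J'$ such that $\tr(\nu y)=0$ for all $y\in\fg_{\ge2}\cap\mathfrak{p}'$.

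In other words, the nilradical $\mathfrak{n}'$ of $\mathfrak{p}'$ meets $\nu+\fg_{\ge-1}$. Contracting with the grading shows that $\nu$ lies in the closed cone $G\mathfrak{n}'$. This cone has dimension at most $2\dim G/P_{J'}$, which is less than the dimension of the orbit of $\nu$, a contradiction. So $\bc(\rho)$ is the cell of the partition $(m,\dots,1)$, whose family consists of the cuspidal representation alone.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:tate}}
We prove the theorem for every $X=X_\uJ$. It suffices to do so with coefficients in $\Lambda$.

\subsubsection{Surjectivity}
Call a unipotent representation \emph{odd} if it occurs in odd degree. By Corollary~\ref{cor:one}, it is enough to show that every unipotent representation is elementary or odd.

First let $\rho$ be cuspidal; the possible types are listed in (L4). For the types in Table~\ref{tab}, the dual $\rho^*$ is also cuspidal, so it lies in $\cF$. Then $\rho$ is elementary by Propositions~\ref{prop:adm} and~\ref{prop:cyc}. The unitary groups are covered by Proposition~\ref{prop:unitary}. In type $E_7$, both cuspidal representations occur in $H^7_c$ of the Coxeter variety \cite{L76}. The boundary strata of its compactification are induced from proper parabolic subgroups, so their cohomology has no cuspidal constituent. Hence these two representations are odd.

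A general $\rho$ occurs in the Harish-Chandra induction of a cuspidal unipotent representation $\rho'$ of the Levi subgroup of an $F$-stable parabolic $P_J$. By (L4), the adjoint group of this Levi subgroup is simple or trivial, so $\rho'$ is elementary or odd. For a sequence $\uJ$ of subsets of $J$, we have $X_\uJ=G^F\times^{P_J^F}X'_\uJ$, where $X'_\uJ$ is the corresponding variety for the Levi subgroup. Hence $\rho$ is elementary or odd as well.

\subsubsection{Injectivity}
Let $z\in\CH^i(X)$ be homologically trivial. Choose $n$ such that $X$ and $z$ are defined over $\mathbb{F}_{q^n}$. Then $\Phi=(F^n)^*$ multiplies $z$ by $q^{ni}$. By the Weil conjectures, there is a polynomial $f$ with $f(q^{ni})=1$ such that $f(\Phi)$ acts on $H^*(X)$ as the projector onto $H^{2i}(X)$.

By surjectivity and Poincar\'e duality, this projector is also induced by a cycle $\sum_ta_t\times b_t$, with $a_t$ of dimension $i$ and $b_t$ of codimension $i$. After averaging, we may assume that this cycle is $G^F$-invariant. Proposition~\ref{prop:inv} then shows that it is rationally equivalent to $f(\Phi)$. Therefore
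\[
z=f(\Phi)z=\sum_t\deg(z\cdot a_t)\,b_t=0.
\]
This completes the proof of Theorem~\ref{thm:tate}. \qed

\begin{remark}
Outside types $E_7$ and $E_8$, we have shown that all of $H^*(X_\uJ)$ is elementary. So the even cohomology of any product of such varieties is algebraic too. We have not identified the motives of the two cuspidal unipotent representations of $E_7$. They occur only in odd degree, but they would be needed to treat all products.
\end{remark}

\section{Construction of Kazhdan--Laumon representations}\label{sec:KL}

Let $P$ be admissible. By condition (b), we can fix $\chi_1\in\Omega^F$ such that $F$ acts trivially on $\Gamma=\Gamma_{\chi_1}$.

\subsection{The glued category and its pairing}

\subsubsection{The monad}
Let $\mathcal{D}^\circ\subset D^b_c(\cP)$ be the full subcategory of complexes $A$ such that $K*A=0$ for every degenerate $K$. It plays the role of the category $\mathcal{D}^0$ of \cite{BP}. It is stable under $G$, $F^*$ and $\cH$, and it contains every $\cW_\chi$.

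Take the category of semisimple complexes in $\cH$, and divide by the morphisms which factor through degenerate ones. This quotient acts on $\mathcal{D}^\circ$. Let $\mathcal{J}$ be its full subcategory of direct sums of the $K_w$ with $w\in\bh$. By Propositions~\ref{prop:mu} and~\ref{prop:tannaka}, $\mathcal{J}$ is closed under convolution, and $\mu_{\chi_1}:\mathcal{J}\to\mathrm{Rep}(\Gamma)$ is a monoidal equivalence.

Let $R\in\mathcal{J}$ be the algebra corresponding to the functions on $\Gamma$, with $\Gamma$ acting by right translation. Left translations make $\Gamma$ act on $R$ by algebra automorphisms.

\begin{defn}
The category $\mathcal{A}_P$ is the category of modules in $\mathcal{D}^\circ$ over the monad $R*-$. For $A,A'\in\mathcal{A}_P$, let $\Ext^i_R(A,A')$ be the space of $R$-linear maps $A\to A'[i]$.
\end{defn}

The groups $G$ and $\Gamma$ act on $\mathcal{A}_P$, and their actions commute. The algebra $R$ is separable, so $\Ext^i_R(A,A')$ is the image of a canonical projector on $\Hom(A,A'[i])$. In particular, $\Ext^*_R(A,A')$ has finite total dimension.

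\subsubsection{Twisted Weil objects}
For $\chi\in\Omega$, we identify $\mu_\chi(R)$ with the algebra of functions on $\Gamma(\chi,\chi_1)$ by sending $f$ to the function $\gamma\mapsto(\gamma f)(1)$. Let $\kappa:F^*R\to R$ be the algebra isomorphism for which $\mu_{\chi_1}(\kappa)\circ F^*$ is the identity. For $a\in\Gamma$, let $\kappa_a$ be its composite with pullback by left multiplication by $a$. By \eqref{eq:semi}, for $\chi\in\Omega^F$ the operator $\mu_\chi(\kappa_a)\circ F^*$ is pullback along the permutation
\begin{equation}\label{eq:perm}
\gamma\longmapsto aF(\gamma)\qquad\text{of }\Gamma(\chi,\chi_1).
\end{equation}

\begin{defn}
An \emph{$a$-twisted Weil object} is an object $A\in\mathcal{A}_P$ with an $R$-linear isomorphism $F^*A\to A$, where $R$ acts on $F^*A$ through $\kappa_a$. For two such objects, set
\[
\langle A,A'\rangle=\sum_i(-1)^i\tr\big(\mathrm{Frob},\Ext^i_R(A,A')^*\big).
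\]
Let $V_a$ be the quotient of the $\Lambda$-vector space on the isomorphism classes of these objects by the left kernel of this pairing. It is a representation of $G^F\times Z_\Gamma(a)$.
\end{defn}

\subsubsection{Averaging over the group}
For $\cG\in D^b_c(G)$, put $(\cG\star A)(x)=\int_g\cG(g)\otimes A(g^{-1}x)$. This operation commutes with $\cH$, so it preserves $\mathcal{D}^\circ$ and lifts to $\mathcal{A}_P$.

\begin{lemma}\label{lem:av}
Let $\cG$ be a Weil complex on $G$ with trace function $t_\cG$, and let $A$ be an $a$-twisted Weil object. Then $[\cG\star A]=\sum_{g\in G^F}t_\cG(g)\,g[A]$ in $V_a$.
\end{lemma}

\begin{proof}
Let $A'$ be another $a$-twisted Weil object, and define a Weil complex on $G$ by $M(g)=\int_yA(y)\otimes\mathbb{D}A'(gy)$, where $\mathbb{D}$ is Verdier duality. Then $\Hom(\cG\star A,A')=\Hom(\cG,\mathbb{D}M)$, functorially in $\cG$. By Yoneda's lemma, the projector onto $R$-linear maps defines a direct summand $M_R$ of $M$. It is compatible with Frobenius because the projector is canonical. We get
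\[
\Ext^*_R(\cG\star A,A')^*=H^{-*}_c(G,\cG\otimes M_R),\qquad\Ext^*_R(gA,A')^*=H^{-*}((M_R)_g).
\]
The assertion now follows from Grothendieck's trace formula.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:KL}}
Decompose the Lang covering of $G$ as $\lambda_*\Lambda=\bigoplus_\rho\rho\otimes\cE_\rho$, where $\rho$ runs over $\Irr G^F$.

\begin{lemma}\label{lem:kill}
If $\rho\notin\cF$ and $A\in\mathcal{D}^\circ$, then $\cE_\rho\star A=0$.
\end{lemma}

\begin{proof}
Suppose first that $\rho$ occurs in no $\sT(K)$. The stalk of $\lambda_*\Lambda\star A$ at $x$ is $\int_hA(F(h)^{-1}hx)$. The fibre of the map $h\mapsto F(h)^{-1}hx$ over a point $Fz$ is $\{h:hx=F(hz)\}$. Let $O$ be the $G$-orbit of $(z,x)$. Through $h\mapsto hz$, this fibre is a torsor over $\{y:(y,Fy)\in O\}$ under the stabilizer of $(z,x)$, which is connected. Its compactly supported cohomology therefore involves only constituents of $\sT(K)$, where $K$ is the constant sheaf on $O$ extended by zero. Hence the $\rho$-part of the stalk vanishes.

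Otherwise, Lemma~\ref{lem:low} and Poincar\'e duality for intersection cohomology show that $\rho^*$ occurs in $\sT(K_w)$ for some degenerate $K_w$. Put $\cG(g)=\int_zK_w(z,gFz)$. Its pullback by $\lambda$ is $G^F$-equivariantly constant with fibre $\sT(K_w)$. So a shift of $\cE_\rho$ is a summand of $\cG$, and it suffices to show that $\cG\star A=0$.

The stalk of $\cG\star A$ at $x$ is the integral over $z$ of
\[
\int_gK_w(g^{-1}z,Fz)\otimes A(g^{-1}x).
\]
For fixed $z$ this is $(K_{w^{-1}}*K'*A)_{Fz}$, where $K'\in\cH$ is the $!$-direct image of the constant sheaf under $g\mapsto(g^{-1}z,g^{-1}x)$. It vanishes because $K_{w^{-1}}*K'$ is degenerate.
\end{proof}

\begin{proposition}\label{prop:family}
Every irreducible constituent of $V_a$ lies in $\cF$.
\end{proposition}

\begin{proof}
The trace function of $\lambda_*\Lambda$ is $|G^F|\,\delta_1$. By Lemmas~\ref{lem:av} and~\ref{lem:kill}, the function $t=\sum_{\rho\in\cF}\dim\rho\cdot t_{\cE_\rho}$ therefore acts on $V_a$ as the scalar $|G^F|$.

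Let $r=\sum_{\rho\in\cF}\dim\rho\cdot\tr\rho$. If $g=\lambda(h)\in G^F$, put $\mathrm{Sh}(g)=hgh^{-1}\in G^F$. Then $t(g)=r(\mathrm{Sh}(g)^{\pm1})$, with the sign fixed by conventions. The regular character is uniform \cite[7.5]{DL}, and each $R_{\tilde E}$ involves only one family. So $r$ is a linear combination of the Deligne--Lusztig characters $R_w=R_{T_w}(1)$. These are invariant under inversion.

They are also invariant under $\mathrm{Sh}$. To see this, recall that for all $p$ and $q$, the character $R_w$ is the trace function of the Grothendieck--Springer sheaf with a $G$-equivariant Weil structure; see \cite[Theorem~1.14]{L90} and \cite[Theorem~5.5]{S}. Replacing $g$ by $\mathrm{Sh}(g)$ composes the Frobenius on the stalk $H^*((G/B)^g)$ with the action of $g^{\pm1}$. That action is trivial, since $g$ fixes $(G/B)^g$ pointwise.

Hence $t=r$. This means that the central idempotent of $\cF$ acts on $V_a$ as the identity.
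\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KL}]
Take $P$ from Table~\ref{tab}; it is admissible by Proposition~\ref{prop:adm}. We compute $V_a^\chi$ for $\chi\in\Omega^F$. By Lemma~\ref{lem:av}, this space is spanned by the classes of the objects $\cL_\chi\star A$. These are $(N,\cL_\chi)$-equivariant, so each has the form $\cW_\chi\otimes M$ for a graded vector space $M$.

We have $\Ext^*(\cW_\chi,\cW_\chi)=H^*(N)=\Lambda$. By Proposition~\ref{prop:mu}, an $R$-module structure on $\cW_\chi\otimes M$ is therefore the same as a $\mu_\chi(R)$-module structure on $M$. In other words, it is a decomposition $M=\bigoplus M_\gamma$ indexed by $\gamma\in\Gamma(\chi,\chi_1)$. Let $\cW_{\chi,\gamma}$ denote $\cW_\chi$ with the module structure given by $\gamma$.

An $a$-twisted Weil structure permutes the summands $\cW_{\chi,\gamma}\otimes M_\gamma$ along the orbits of \eqref{eq:perm}. Summands which are moved contribute zero to every trace. A fixed summand contributes a scalar multiple of $[\cW_{\chi,\gamma}]$, where $\cW_\chi$ has its standard Weil structure. For fixed $\gamma$ and $\gamma'$ we have $\langle\cW_{\chi,\gamma},\cW_{\chi,\gamma'}\rangle=\delta_{\gamma,\gamma'}$. Thus $V_a^\chi$ has a basis indexed by
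\[
\{\gamma\in\Gamma(\chi,\chi_1):\gamma F(\gamma)^{-1}=a\}.
\]
The groups $Z_\Gamma(a)$ and $L_\chi^F$ permute this basis by left and right translation.

By Lang's theorem, this set is nonempty for exactly one $L^F$-orbit of $\chi$, namely the one attached to the conjugacy class of $a$. In that case it is a torsor under both $Z_\Gamma(a)$ and $\Gamma_\chi^F$. Choosing a point identifies these two groups, and it gives $V_a^\chi\cong\bigoplus_\sigma\sigma\otimes\sigma^*$.

Let $\rho_{a,\sigma}$ be the member of $\cF$ with $\rho_{a,\sigma}^\chi\cong\sigma$. By Theorem~\ref{thm:forms}, this defines a bijection $\mathcal{M}(\Gamma)\to\cF$. By Proposition~\ref{prop:family} and the same theorem, the multiplicity space of each irreducible representation in $V_a$ can be read off from the spaces $V_a^\chi$. We conclude that $V_a\cong\bigoplus_\sigma\rho_{a,\sigma}\otimes\sigma^*$.
\end{proof}

\begin{remark}
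The proof shows that $V_a$ is spanned by the $G^F$-translates of the objects $\cW_{\chi,\gamma}$. Up to shift, these are simple perverse sheaves on $G/P$.
\end{remark}

\end{document}
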